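# Exact Community Detection Below the Grover Bound on Two Quantum Architectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hybrid quantum-classical methods for community detection split a network into subproblems, but do not guarantee the best partition. We give a decomposition that does. With quantum random-access memory, it finds the maximum-modularity division of any $n$-vertex network into two communities in time $2^{3n/8+o(n)}=O(1.297^n)$. Without such memory, it uses $O(2^{0.476n})$ elementary gates. Both bounds are exponentially smaller than the $2^{n/2}$ cost of Grover search. They hold in the worst case for all quadratic unconstrained binary optimization (QUBO) problems.

## 1 Introduction

Dividing a network into two communities of maximum modularity [2] is NP-hard [3], and it has become a test problem for quantum optimization. There are two approaches to it.

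The first is heuristic. Shaydulin, Ushijima-Mwesigwa, Safro, Mniszewski and Alexeev [1] fix most of the vertices and reoptimize the rest by quantum annealing or the Quantum Approximate Optimization Algorithm. Their method is portable across architectures and works well on their benchmarks, but it can stop at a local optimum. So can quantum versions of the Louvain method [4].

The second is exact. Branch and bound [5] always returns an optimum. In the worst case, the best published classical bound comes from Williams' algorithm [6]. Combined with the recent bound $\omega\le 9/4$ on the matrix multiplication exponent [7], it takes time $2^{3n/4+o(n)}$ for polynomially bounded weights. Quantum maximum finding [8] takes time $2^{n/2}$, up to a polynomial factor. Short-path algorithms [9, 10] and their successors [11, 12] reach $2^{(1/2-c)n}$. However, their constant $c$ depends on the density of near-optimal states, or on the regularity and normalized optimum of the instance, and it can tend to zero. Sparse instances admit faster algorithms (see [13]). We know of no published quantum time exponent below $1/2$ that holds for all instances.

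We obtain the exponent $3/8$ with quantum random-access memory (QRAM) and $0.476$ with ordinary circuits. No assumption is made on the graph or its energy landscape, and weights may be exponentially large.

Several ingredients are known. We start from the two-replica identity behind cluster moves for spin glasses [14], which has an analogue in lattice sampling [15]. Giving one solution many representations is the idea of Howgrave-Graham and Joux [16]. Hiding a wanted element in a random list is due to Ambainis [17], and [18] combines these two ideas for random Subset Sum. We use Belovs' electric-network walk [19] and represent subroutines by paths, following Jeffery and Zur [20]. Our contribution is a worst-case recursive decomposition of quadratic objectives, together with a walk that searches it.

## 2 Methodology

There are three obstacles. First, the parts of a global optimum need not be good solutions of the corresponding subproblems. Second, listing all good solutions of a subproblem would cancel the quantum speedup. Third, the decomposition must also work for the merely good solutions that recursive calls look for.

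For a graph $(V,E)$ with adjacency matrix $A$ and degrees $d_i$, the modularity of $x\in\{\pm1\}^V$ is
$$\frac1{4|E|}\sum_{i,j}\Big(A_{ij}-\frac{d_id_j}{2|E|}\Big)x_ix_j .$$
Put $J_{ij}=2|E|A_{ij}-d_id_j$. For $X\subseteq V$ and $x\in\Omega_X=\{\pm1\}^X$, let
$$f_X(x)=\sum_{i<j,\ i,j\in X}J_{ij}x_ix_j .$$
We must maximize $f_V$. From now on the $J_{ij}$ are arbitrary integers with $\mathrm{poly}(n)$ bits. This covers weighted networks and, with one extra spin to carry linear terms, every QUBO.

Replace $J_{ij}$ by $2^{n^2+2}J_{ij}+2^{(i-1)n+j}$. Every new maximizer is an old one, and now $f_X(x)=f_X(x')$ only if $x'=\pm x$.

Let $x^T$ denote $x$ with the spins in $T\subseteq X$ flipped. Terms crossing $T$ change sign, so
$$f_X(x)+f_X(x^T)=2f_T(x_T)+2f_{X\setminus T}(x_{X\setminus T}).\tag{1}$$
Suppose that $z$ is the configuration we want, and that a $2^{-g}$ fraction of all configurations are good. Then $z^T$ is good for a $2^{-g}$ fraction of the sets $T$. For these sets, (1) says that $z$ scores well on two subproblems that do not interact. We store a short list of solutions to one subproblem and search the other recursively. Algorithm 1 gives the outline, and Section 3 defines its terms.

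```
Algorithm 1: Exact community detection
  compute the first quantiles of f_V
  for each of poly(n) thresholds θ:
      search Finder(V, θ) by a quantum walk
  return the best configuration found

Finder(X, θ) is a network whose paths do the following:
  choose T ⊆ X and compute the quantiles of T and X \ T
  stop unless this split is admissible
  name the two parts S and R
  load a list of good configurations of S
  continue through Finder(R, θ_R)
  join its output to one entry of the list
```

## 3 Implementation details and Results

A QRAM gate swaps a work qubit with the memory qubit selected by an address register. Time counts these gates and one- and two-qubit gates. Logarithms are binary, and $h$ is the binary entropy. We write $a\lesssim b$ if $a\le n^{C}b$ for an absolute constant $C$. Throughout, $t=|X|$, and we drop the subscript of $f_X$ when it is clear.

### 3.1 Networks

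A *network* is a rooted graph with positive edge weights $w_e$. Its weight is $\sum_e w_e$, and the energy of a flow $\phi$ is $\sum_e\phi_e^2/w_e$. Scaling all weights by $\lambda$ multiplies the weight by $\lambda$ and divides energies by $\lambda$.

We use the following theorem of Belovs [19]. Suppose that the weight is at most $W$. Suppose also that, whenever marked vertices exist, some unit flow from the root to them has energy at most $\rho$. Then $O(\sqrt{W\rho})$ walk steps decide with bounded error whether marked vertices exist.

A step reflects about the vector $\sum_{e\ni v}\sqrt{w_e}|e\rangle$ at each unmarked vertex $v$ and crosses edges reversibly. It needs only the ratios of weights at a vertex. We require that a step can be implemented in polynomial time with error $O(2^{-n})$, which is negligible over all our runs.

**Subroutines.** Suppose a circuit $U=U_\ell\cdots U_1$, given a vertex $v$, prepares $\sum_u\sqrt{P(u)}|u\rangle$ with error $O(2^{-n})$. Assume that the gate $U_i$ is computable from $i$ in polynomial time. This holds for our circuits, which are nested loops of fixed lengths.

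A *bundle of scale $\lambda$* joins $v$ to each $u$ by a path of $\ell+1$ edges, each of weight $\lambda(\ell+1)P(u)$. Its weight is $\lambda(\ell+1)^2$. The unit flow distributed according to $P$ has energy $1/\lambda$.

To implement a bundle, store edge $i\in\{0,\dots,\ell\}$ of the path to $u$ as
$$|v,i\rangle\otimes U_{i+1}^{-1}\cdots U_\ell^{-1}|u\rangle .$$
The weighted sum of the first edges is then proportional to $|v,0\rangle|0\rangle$, up to the stated error. The reflection at an interior vertex uses one gate $U_i$, and the last edge displays $u$. Steps therefore take polynomial time even when $P$ is unknown.

An outcome $|u\rangle$ may include a leftover work state. We allow this only when the network beyond $u$ ignores that state and is attached through $u$ alone.

**Finders.** A *finder* for $L\subseteq\Omega_X$ is a network with pendant edges, called *exits*, labelled by elements of $L$. It has *cost* $W$ and *overhead* $\Lambda\ge1$ if:

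1. its weight is at most $\Lambda W$;
2. the exits with any one label have total weight at most $\Lambda$;
3. for each $z\in L$, some unit flow from the root through the exits labelled $z$ has energy at most $\Lambda$.

Marking the ends of exits lets us test whether some element of $L$ satisfies a polynomial-time predicate. Binary search on the value and on the spins then finds the best such element in time $\lesssim\Lambda\sqrt W$.

A *connector* is a finder with polynomial overhead and exactly one exit per label. That exit has weight 1 and is described by its label alone. If membership in $L$ can be tested in polynomial time, then $L$ has a *plain connector* of cost $2^t$: join the root to every $x\in\Omega_X$ by a unit edge, and add an exit when $x\in L$.

**Lemma 1 (products).** *Let $S$ and $R$ be disjoint. Let $L_S\subseteq\Omega_S$ have a polynomial-time membership test, a size $c$ known within a constant factor, and a connector of cost $W_S$. Let $L_R\subseteq\Omega_R$ have a finder of cost $W_R$ and overhead $\Lambda$. For each integer $1\le s\le c$, the set $L_S\times L_R$ has a finder of overhead $\lesssim\Lambda$ and cost*
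$$\frac{s^2\,2^{|S|}}{c}+W_S+\frac cs\,W_R+c\,|L_R|.\tag{2}$$
*The last term accounts only for the exits.*

*Proof.* A *list* is a tuple $(a_1,\dots,a_s)\in L_S^s$. An *open list* has one empty slot. There are $1/P$ open lists, where $P=1/(sc^{s-1})$.

Fixed-point amplitude amplification [21] prepares the uniform superposition over $L_S$, with error $\epsilon$, in $O(\sqrt{2^{|S|}/c}\,\log(1/\epsilon))$ rounds. Hence a circuit of length $\lesssim s\sqrt{2^{|S|}/c}$ prepares the uniform superposition over open lists. The network has four layers.

- Join the root to the open lists by a bundle of scale 1.
- At each open list attach the connector, scaled by $P$. Its exit $a$ leads to the list obtained by putting $a$ in the empty slot. A list does not record which slot was filled, so it has $s$ such edges.
- At each of the $c^s$ lists attach the finder for $L_R$, scaled by $P$.
- Extend each exit of these copies, with label $b$, by $s$ new exits of the same weight, labelled $(a_1,b),\dots,(a_s,b)$.

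The unknown $P$ cancels from all local ratios. The first three layers give the first three terms of (2). There are $1/P$ pairs consisting of a list and a slot holding a given $a$. So each label $(a,b)$ has exit weight at most $\Lambda$, which gives the fourth term.

For a target $(a,b)$, send flow $P$ to each open list and through the exit $a$ of its connector. This has energy $\lesssim1$. A list with $m$ copies of $a$ receives flow $mP$. Route it to the exits labelled $b$, and then split it equally among those $m$ slots. This part has energy at most
$$2\Lambda\sum_{\text{lists}}Pm^2=2\Lambda\Big(1+\frac{s-1}{c}\Big)\le4\Lambda.\qquad\square$$

### 3.2 A single split

Let $N_X(v)=|\{x:f_X(x)\ge v\}|$, and call $N_X(f_X(x))$ the *rank* of $x$. Integers $q_0,\dots,q_t$ are *quantiles* of $X$ if
$$2^{t-j-4}\le N_X(q_j)\le2^{t-j+4}\quad\text{for all }j,\qquad q_t=\max f_X .$$
For $j\le0$ we take $q_j$ to be minus the sum of the absolute couplings in $X$, so that $N_X(q_j)=2^t$.

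**Lemma 2.** *Let $0\le g\le t/6$ be an integer, and let $q_g$ be given. If $L=\{f\ge\theta\}$ has size $\lesssim2^{t-2g}$, then $L$ has a finder of cost $2^{t-g}$ and polynomial overhead. It also has a connector of cost $2^{t-g}+2^{4g}|L|$.*

*Proof.* Let $Y=\{f\ge q_g\}$ and $\lambda=2^{g-t}$, so that $\lambda|Y|=\Theta(1)$. Join the root to each $T\subseteq X$ by an edge of weight $\lambda$. At $T$ attach the finder of Lemma 1 for $\Omega_T\times\Omega_{X\setminus T}$, scaled by $\lambda$. Use plain connectors for both factors and $s=\min(4^g,2^{|T|})$.

In branch $T$, delete an exit labelled $x$ unless
$$f(x)+f(x^T)\ge\theta+q_g.\tag{3}$$
A surviving edge remains an exit if $x\in L$ and $x^T\in Y$. Otherwise it is an unlabelled dead end.

By (1), the surviving edges at a vertex correspond to the slots whose values $f_T(a_i)$ reach a known threshold. Store the keys $(f_T(a_i),i)$ in a binary trie, with a count at each node and a fixed address for each possible node. The memory contents depend only on the list. Insertion, deletion, counting, ranking and selection take polynomial time, and hence so does a walk step.

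The address space has size $2^{\mathrm{poly}(n)}$, but the number of nonzero cells is at most the running time. By [22], such sparse memory can be compressed with polynomial overhead in time.

If (3) holds, then either one of $x,x^T$ lies in $L$, or both lie in $Y$. So at most $2|L|2^t+|Y|^2\lesssim2^{2t-2g}$ pairs $(x,T)$ survive. By (2), the total weight is
$$\lesssim\lambda\sum_T\big(2^{4g}+2^{|T|}+2^{t-|T|}+2^{t-2g}\big)+\lambda2^{2t-2g}\lesssim2^{5g}+2^g(3/2)^t+2^{t-g}.$$
This is $\lesssim2^{t-g}$, because $g\le t/6$ and $3/2<2^{2/3}$.

Each label has exit weight $\lambda|Y|=O(1)$. For $z\in L$, divide the flow equally among the $|Y|$ branches with $z^T\in Y$. The energy is $\lesssim1/(\lambda|Y|)\lesssim1$.

To obtain a connector, add a vertex $[x]$ with a unit exit for every $x\in L$. Join it to new vertices $[x,T]$, one for each $T$, by edges of weight $\lambda$. If $x^T\in Y$, the old exits labelled $x$ in branch $T$ correspond bijectively to that branch's open lists. Join $[x,T]$ to their ends by a bundle of scale $\lambda$, whose circuit has length $\lesssim4^g$.

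The added weight is $\lesssim2^g+\lambda|Y|2^{4g}\lesssim2^{4g}$ per label. The flow for $z$ reaches the old exits uniformly, so it continues backwards through these bundles to $[z]$ with energy $O(1)$. $\square$

**Lemma 3.** *With failure probability at most $4^{-n}$, a quantile $q_j$ can be computed in time $\lesssim2^{j/2}$ on $\mathrm{poly}(n)$ qubits. With QRAM, all quantiles of $X$ can be computed in time $\lesssim2^{5t/12}$, with the same failure probability.*

*Proof.* Use exhaustive search if $t<16$, and take $q_j=q_0$ if $j<4$. Otherwise put $K=2^{t-j}$ and identify $\Omega_X$ with $\mathbb F_2^t$. Let $D$ be the solution set of $t-j$ uniformly random affine equations. Points belong to $D$ pairwise independently, each with probability $1/K$.

Order $\Omega_X$ by decreasing $f$. By Markov's and Chebyshev's inequalities, the following hold together with probability at least $1-\frac1{16}-\frac1{15}-\frac1{16}>0.8$:

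- $D$ misses the first $\lfloor K/16\rfloor$ points;
- $D$ meets the first $15K$ points;
- $|D|\le2^{j+4}$.

Each value of $f$ occurs at most twice, so $\max_Df$ is then a valid $q_j$. Maximum finding [8] computes it in time $\lesssim2^{j/2}$. The median of $O(n)$ trials has the required reliability.

For the second claim, use this method for $j\le5t/6$. For larger $j$, apply Lemma 2 with $g=\lfloor t/6\rfloor$ and $L=\{f\ge q_{2g}\}$. This set contains the first $15K$ points. Its finder maximizes $f$ over $L\cap D$ in time $\lesssim2^{(t-g)/2}\lesssim2^{5t/12}$. $\square$

### 3.3 Recursive splitting

Our recursion needs more than a bound on the rank of its target. Call an integer $\theta$ *$g$-regular* for $X$ if
$$\sum_{x\in\Omega_X}2^{\beta_0(f(x)-\theta)}\le2^{t-g}\quad\text{for some }\beta_0\ge0 .$$
This implies $N_X(\theta)\le2^{t-g}$, and it implies $g'$-regularity for every $g'\le g$. The algorithm need not know $\beta_0$.

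**Lemma 4.** *Let $\theta$ be $g$-regular for an integer $g\ge5$. From $q_0,\dots,q_g$ one can compute $\beta>0$ and an index $0\le j\le g-5$ such that $w(x)=2^{\beta(f(x)-\theta)}$ satisfies*
$$\sum_xw(x)\lesssim2^{t-g},\qquad w(y)\ge2^{j-g}\ \text{ whenever }f(y)\ge q_j .$$

*Proof.* For $0\le i\le g-5$ we have $N_X(q_i)>2^{t-g}$, so $q_i<\theta$. Define
$$\beta=\max_{0\le i\le g-5}\frac{g-i-4}{\theta-q_i},$$
and let $j$ attain the maximum. This gives the second claim.

Regularity gives $2^{t-i-4}\,2^{-\beta_0(\theta-q_i)}\le2^{t-g}$ for each such $i$, so $\beta\le\beta_0$. Hence the points with $f\ge\theta$ contribute at most $2^{t-g}$ to the sum.

The remaining points have $w<1$, so those of rank at most $2^{t-g+9}$ contribute at most $2^{t-g+9}$. Any other point has rank in $(2^{t-i+4},2^{t-i+5}]$ for some $i\le g-5$. It then satisfies $f<q_i$ and $w\le2^{i-g+4}$. Each such range contributes at most $2^{t-g+9}$. $\square$

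For $T\subseteq X$ write $X_1=T$, $X_2=X\setminus T$, $t_i=|X_i|$, and
$$\delta=t-\log\binom t{t_1}\ \ge\ t\big(1-h(t_1/t)\big).$$
A *task* consists of such a split, the quantiles of both parts, integers $0\le k_i\le t_i$, and a $k_i$-regular threshold $\theta_i$ for each $X_i$, subject to
$$k:=k_1+k_2\le2g-\delta.\tag{4}$$
To *solve* a task is to give a finder of cost $2^{t-k}$ for some superset of $\{f_{X_1}\ge\theta_1\}\times\{f_{X_2}\ge\theta_2\}$.

**Lemma 5 (decomposition).** *Let $\theta$ be $g$-regular for an integer $g\ge5+\log(t+1)$, and let $q_0,\dots,q_g$ be given. Suppose that every task can be solved with overhead $\Lambda$. Suppose also that the quantiles of any $m$ spins can be computed in time $\lesssim2^{\alpha m/2}$ with failure probability at most $4^{-n}$. Then $L=\{f\ge\theta\}$ has a finder of overhead $\lesssim\Lambda$ and cost*
$$2^{t-g}+2^{g-t}(1+2^\alpha)^t.\tag{5}$$

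*Proof.* Take $\beta,j,w$ from Lemma 4. Put $Y=\{f\ge q_j\}$ and $\lambda=2^{j-t}$, so that $\lambda|Y|=\Theta(1)$.

For a split $T$, let $Z_i=\sum_{a\in\Omega_{X_i}}2^{2\beta f_{X_i}(a)}$ and $\Gamma(T)=2^{-2\beta\theta}Z_1Z_2$. By (1), $\Gamma(T)=\sum_xw(x)w(x^T)$. Therefore
$$\sum_T\Gamma(T)=\Big(\sum_xw(x)\Big)^2\lesssim2^{2t-2g}.\tag{6}$$

*Thresholds.* From the quantiles $q^{(i)}_m$ of $X_i$, compute
$$\zeta_i=\max_{0\le m\le t_i}\big(t_i-m+2\beta q^{(i)}_m\big)+\lceil\log(32(t_i+1))\rceil .$$
Then $Z_i\le2^{\zeta_i}\lesssim Z_i$. For the first inequality, group points into the rank ranges used in Lemma 4, and bound the top 16 points by the maximum. The second follows from the lower bounds on $N_{X_i}(q_m^{(i)})$.

For $k_i>0$ set
$$\theta_i=\lceil(\zeta_i-t_i+k_i)/(2\beta)\rceil,$$
which is $k_i$-regular with parameter $2\beta$. For $k_i=0$ set $\theta_i=q^{(i)}_0$, which is $0$-regular with parameter 0. Call a task obtained in this way *admissible* if
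$$k=\lfloor2g-\delta\rfloor\qquad\text{or}\qquad\zeta_1+\zeta_2-2\beta\theta\ge t-k+j-g-2.\tag{7}$$

*Construction.* Join the root to every $T$ by an edge of weight $\lambda$. Follow it with a bundle of scale $\lambda$ that computes the quantiles of both parts. The circuit's output is within $O(2^{-n})$ of a state supported on correct quantiles, and we use that state to define the bundle.

Consider an outcome of probability $P$. For each of its polynomially many admissible tasks, add an edge of weight $\lambda P$ leading to that task's finder, scaled by $\lambda P$. An exit keeps its label $x$ if $x\in L$ and $x^T\in Y$. Otherwise it becomes a dead end. Each label thus has exit weight $\lesssim\lambda|Y|\Lambda\lesssim\Lambda$.

*Weight.* The root edges and bundles weigh $\lesssim\lambda\sum_T(2^{\alpha t_1}+2^{\alpha t_2})$, which is covered by the second term of (5).

Now fix $k$. The first alternative in (7) holds for at most $(t+1)2^{t-2g+k+1}$ sets $T$. The second forces $\Gamma(T)\gtrsim2^{t-k+j-g}$, so by (6) it can hold for only $\lesssim2^{t-j+k-g}$ sets. In both cases the scales sum to $\lesssim2^{k-g}$. The tasks with this $k$ therefore weigh
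$$\lesssim2^{k-g}\cdot\Lambda2^{t-k}=\Lambda2^{t-g}.$$

*Flow.* Fix $z\in L$. At most $(t+1)2^{t-2g}\le|Y|/2$ sets have $\delta>2g$. So at least $|Y|/2$ sets $T$ satisfy both $z^T\in Y$ and $\delta\le2g$. Fix one of them and any outcome of its bundle, and put
$$\kappa_i=t_i-\zeta_i+2\beta f_{X_i}(z_{X_i})\le t_i .$$
If $k_i=0$ or $k_i\le\kappa_i$, then $f_{X_i}(z_{X_i})\ge\theta_i$. By (1) and Lemma 4,
$$\kappa_1+\kappa_2=t-\zeta_1-\zeta_2+\beta\big(f(z)+f(z^T)\big)\ge t-\zeta_1-\zeta_2+2\beta\theta+j-g .$$
Hence $k_i=\max(0,\lfloor\kappa_i\rfloor)$ satisfies the second alternative in (7). If this pair violates (4), decrease its entries until $k=\lfloor2g-\delta\rfloor$. Either way, some admissible task contains $z$.

Divide the flow equally among these sets $T$, then among outcomes according to their probabilities. Route it through the finder of such a task. The energy is $\lesssim\Lambda/(\lambda|Y|)\lesssim\Lambda$. $\square$

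### 3.4 Results

**Theorem 1.** *With QRAM, a maximizer of $f_V$, and hence a maximum-modularity division into at most two communities, can be found with probability at least $2/3$ in time $2^{3n/8+O(\log^2n)}$.*

**Theorem 2.** *Without QRAM, the same problem can be solved with probability at least $2/3$ using $O(2^{0.476n})$ one- and two-qubit gates on $O(2^{0.051n})$ qubits.*

Both proofs establish the following statement, each for its own function $\gamma(t)\le t/4$.

> **(F)** Let $0\le g\le\gamma(t)$ be an integer, let $\theta$ be $g$-regular for $X$, and let $q_0,\dots,q_g$ be given. Then $\{f_X\ge\theta\}$ has a finder of cost $2^{t-g}$ and overhead $n^{O(\log(t+2))}$.

**From (F) to an algorithm.** Assume $n$ is large, and put $g=\lfloor\gamma(n)\rfloor$. Compute $q_0,\dots,q_{g+8}$ for $V$ in time $\lesssim2^{g/2}$. Write $q=q_{g+8}$ and $F=\max f_V$. Since $N_V(q)>2$, we have $F\ge q+1$.

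One of the first $\mathrm{poly}(n)$ numbers $\Delta=(1+1/n)^i$, $i\ge0$, satisfies $\Delta\le F-q\le(1+1/n)\Delta$. For this $\Delta$, take $\theta=\lceil q+\Delta\rceil\le F$ and $\beta_0=n/\Delta$. In the sum defining regularity, points with $f\ge q$ contribute at most 2 each, and the others at most $2^{-n}$ each. The sum is at most $2^{n-g-3}+1$, so $\theta$ is $g$-regular.

Algorithm 1 tries every $\Delta$, stops each run at the time bound given by (F), and returns the best configuration found. It finds an optimum with high probability in
$$2^{(n-g)/2}\,n^{O(\log n)}\tag{8}$$
walk steps.

**The common induction.** We prove (F) by induction on $t$. If $g<5+\log(t+1)$, the plain connector suffices. Otherwise we apply Lemma 5, so we must solve an arbitrary task.

Name its two parts $S$ and $R$, in an order chosen below, and set
$$L_S=\{f_S\ge q^{(S)}_{k_S-4}\},\qquad L_R=\{f_R\ge\theta_R\},\qquad\sigma=\max\big(0,k_R-\gamma(t_R)\big).$$
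We have $2^{t_S-k_S}\le|L_S|\le2^{t_S-k_S+8}$. Upper level sets are nested, so $L_S$ contains $\{f_S\ge\theta_S\}$. Also $|L_R|\le2^{t_R-k_R}$.

Apply (F) to $R$ with parameter $\min(k_R,\lfloor\gamma(t_R)\rfloor)$. This gives $W_R=O(2^{t_R-k_R+\sigma})$. Lemma 1 with $s=2^{\lfloor\sigma\rfloor}$ then solves the task, provided that
$$\text{(a)}\ \ \sigma\le t_S-k_S,\qquad\text{(b)}\ \ 2\sigma+k_S\le t-k,\qquad\text{(c)}\ \ W_S\lesssim2^{t-k}.$$
Indeed, (a) ensures $s\le|L_S|$. Conditions (b) and (c) bound the first two terms of (2), and its last two terms are $O(2^{t-k})$. If $\sigma=0$, then (a) and (b) hold automatically, since $k\le t/2$.

By (4), $\delta\le t/2$. Thus $h(t_1/t)\ge1/2$, and both parts have size at most $0.9t$. The recursion has logarithmic depth, and each level multiplies the overhead by a fixed polynomial. A vertex has $O(\log n)$ nested components, so steps remain polynomial-time.

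It remains to check (a)–(c) and to bound the second term of (5). We use the standard inequality
$$h(p)+ap\le\log(1+2^a).\tag{9}$$

*Proof of Theorem 1.* Take $\gamma(t)=t/4$. Lemma 3 gives $\alpha=5/6$. Since $1+2^{5/6}<2^{3/2}$ and $g\le t/4$, the second term of (5) is at most the first.

In the rest of this proof, sizes and exponents are divided by $t$. Let $X_1$ be the larger part, of size $p\ge1/2$. By (4), $k\le h(p)-1/2$. Apply (9) with $a=5/6$ and with $a=9/14$, noting that
$$(1+2^{9/14})^7<2.5615^7<724<2^{19/2}.$$
We obtain
$$k+\tfrac56p\le1,\qquad7k+\tfrac92p\le6.\tag{10}$$
When $\sigma>0$, condition (a) reads $k+\frac34t_R\le1$. This follows from (10) for either choice of $R$.

*Case 1: $k_2\ge3k-1-p/2$.* Take $S=X_2$ and $R=X_1$. The plain connector satisfies (c), because $1-p\le1/2\le1-k$. If $\sigma>0$, then
$$2\sigma+k_S=2k-k_2-p/2\le1-k,$$
which is (b).

*Case 2: $k_2<3k-1-p/2$.* Take $S=X_1$ and $R=X_2$. If $\sigma>0$, then
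$$2\sigma+k_S=k+k_2-(1-p)/2<4k-3/2\le1-k,$$
which is (b).

For (c), put $e=p+k-1$. If $e\le0$, the plain connector suffices. Otherwise, (10) and the case assumption give
$$e\le p/6,\qquad k_1>1+p/2-2k\ge5e .$$
So Lemma 2 applies to $L_S$ with parameter $\lfloor et\rfloor$. The two terms in its connector cost have exponents $p-e$ and $4e+p-k_1\le p-e$. Since $p-e=1-k$, condition (c) holds.

This proves (F), and (8) gives the theorem. $\square$

*Proof of Theorem 2.* Take
$$\gamma(t)=\min\big(t/5,\ n/20+t/10\big).$$
Compute quantiles by the first part of Lemma 3, so $\alpha=1$. Since $3<2^{8/5}$ and $g\le t/5$, the second term of (5) is again at most the first.

By (4) and (9), each part satisfies $k+t_i\le(\log3-3/5)t<t$. Thus the plain connector gives (c). The same inequality gives $k\le t_S$, so $\sigma\le k_R\le t_S-k_S$, which is (a).

Let $R$ be the part minimizing $k_i-\gamma(t_i)$. Then $\sigma\le k/2\le t/5$, and
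$$2\sigma+k_S\le\sigma+k\le3t/5\le t-k,$$
which is (b). This proves (F) without Lemma 2 or its tries.

Next we bound the memory. Put $u=\max(t_1,t_2)-t/2$. Since $\gamma(m)=m/5-\max(0,m-n/2)/10$ and $t\le n$, we have
$$\gamma(t_1)+\gamma(t_2)\ge t/5-u/10 .$$
Pinsker's inequality gives $\delta\ge2u^2/(t\ln2)$. If $\sigma>0$, the choice of $R$ and (4) now yield
$$\sigma\le\gamma(t)-\frac\delta2-\frac{\gamma(t_1)+\gamma(t_2)}2\le\frac n{20}+\frac u{20}-\frac{u^2}{t\ln2}\le\frac n{20}+\frac{t\ln2}{1600}<0.0505\,n .$$

The walk stores one list per recursion level, and everything else takes polynomial space. It therefore uses $M\lesssim2^{0.0505n}$ qubits. A QRAM gate on $M$ qubits can be replaced by $O(M\log M)$ elementary gates, using one controlled swap per address.

Finally, $\gamma(n)=0.15n$. By (8), the total number of gates is $2^{(0.425+0.0505)n+O(\log^2n)}=O(2^{0.476n})$. $\square$

## 4 Discussion

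The local search of [1] separates a subproblem from the network by fixing its boundary. Identity (1) cancels the boundary instead, and Lemma 5 shows that enough of the resulting splits retain the optimum. One construction then gives exact algorithms on two architectures. It applies equally to weighted Max-Cut, weighted Max-2-SAT and Ising ground states.

These results are asymptotic, and we report no experiments. Both algorithms need fault tolerance and exponential memory, so they do not replace heuristics on present hardware. The exponent $3/8$ is half the classical exponent $3/4$, and we claim no super-quadratic advantage over classical algorithms. We also do not know whether $3/8$ is optimal. Subset Sum, a special case of QUBO, has a quantum algorithm with exponent $2/7$ [23]. Extending the method to more than two communities is open, since (1) relies on binary labels.
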